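# When is the percolation threshold asymptotic to one over the degree?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which sequences of transitive graphs of superlinear growth satisfy $p_c\sim1/\Delta$, where $\Delta$ is the degree. The only obstruction is a finite set of at least $\Delta/4$ vertices with $O(\Delta)$ boundary edges. In particular, Penrose's theorem on spread-out percolation holds on every transitive graph of superlinear growth, with a universal polynomial rate. For regular graphs without symmetry, we obtain the Erdős–Rényi phase transition from an isoperimetric inequality of any dimension greater than one. The proof reverses the epidemic interference argument of Frei and Perkins.

## 1. Introduction

Graphs are simple, connected and locally finite, and transitive means vertex-transitive. We write $\mathbb P_p$ for Bernoulli bond percolation, $\partial A$ for the edge boundary of $A$, and $B_r$ for a ball of radius $r$. A transitive graph has *superlinear growth* if $\sup_r|B_r|/r=\infty$. All other infinite transitive graphs have $p_c=1$. The *power* $H^r$ of a graph $H$ joins distinct vertices at distance at most $r$.

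Every infinite $\Delta$-regular graph has $p_c\ge1/(\Delta-1)$. We determine when this branching-process bound is asymptotically exact, that is, which sequences of transitive graphs satisfy
$$\Delta\,p_c\to1. \tag{1}$$

### Previous results

Kesten [11] proved (1) for $\mathbb Z^d$ as $d\to\infty$. Penrose [14] proved it for spread-out lattices; see also [1]. For those lattices the rate of convergence was studied by van der Hofstad and Sakai [9], Frei and Perkins [6], and Hong [10]. Spanos and Tointon [15] extended Penrose's theorem to the powers of a fixed transitive graph of superlinear *polynomial* growth.

Easo and Hutchcroft [5] showed that (1) can fail, giving examples with $\Delta\to\infty$ and $p_c>3/\Delta$. They conjectured a universal bound $p_c\le C/\Delta$ under superlinear growth. Hartarsky, Severo and Teixeira [7] recently proved this conjecture. Their isoperimetric criterion requires the expected degree to be a large constant, so it does not decide when (1) holds.

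For finite regular graphs, Diskin, Erde, Kang and Krivelevich [3] obtained the Erdős–Rényi giant component at $p=(1+\varepsilon)/\Delta$ under linear expansion, $|\partial A|\ge C|A|$. Without a global hypothesis, only components of order $\Delta$ are guaranteed; see [2].

### New results

For a $\Delta$-regular graph $G=(V,E)$, finite or infinite, and integers $j,k\ge1$, put
$$\Phi_j=\inf\Big\{\frac{|\partial A|}{\Delta}:\ A\text{ finite},\ \frac{j\Delta}4\le|A|\le\frac{|V|}2\Big\},\qquad b=\Phi_1,\qquad I_k=\Big(\sum_{j\ge1}\Phi_j^{-k}\Big)^{-1/k},$$
with $\inf\emptyset=\infty$. We call $b$ the *bottleneck* of $G$. Always $I_k\le b\le\lceil\Delta/4\rceil$. For example, the Cartesian product $K_n\square\mathbb Z^2$ has $b\le4$.

**Theorem 1.** There are universal constants $c,C>0$ such that every transitive graph of superlinear growth satisfies
$$\Delta p_c\le1+Cb^{-1/40},$$
and also satisfies $\Delta p_c\ge1+cb^{-1/2}$ if $b\le c\Delta^{2/3}$. Consequently, a sequence of such graphs satisfies (1) **if and only if** $b\to\infty$.

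By Lemma 10 below, a bounded bottleneck at large degree forces an invariant partition into blocks of size $O(\Delta)$, in which each vertex has $O(1)$ neighbours outside its block. This is often easy to rule out.

**Corollary 2.** There is a universal $C$ such that a transitive graph $G$ of superlinear growth satisfies $\Delta p_c\le1+C\Delta^{-1/80}$ in each of the following cases:

1. $G=H^r$ for some transitive graph $H$ and some $r\ge2$;
2. $G$ is edge-transitive;
3. $G$ is a Cayley graph of a torsion-free group, for any finite generating set.

Case 1 removes the polynomial growth assumption from [15] and is uniform in $H$. The upper bounds come from a result that needs no symmetry.

**Theorem 3.** For each $k\ge1$ there is a constant $C_k$ with the following property. Let $0<\varepsilon\le1/2$, let $G$ be $\Delta$-regular with $\Delta\ge C_k\varepsilon^{-12k-4}$, and let $m$ be an integer with
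$$C_k\varepsilon^{-3k-2}\le m\le I_k/2.$$
Put $p=(1+\varepsilon)/\Delta$. Then for all $S,T\subset V$ with $|S|,|T|\ge m$ and $V\setminus T$ finite,
$$\mathbb P_p(S\nleftrightarrow T)\le\exp(-\varepsilon^{3k+1}m/C_k).$$
In particular, if $G$ is infinite then $p_c\le(1+\varepsilon)/\Delta$.

**Corollary 4.** Let $G_n$ be $\Delta_n$-regular, with $I_k(G_n)\to\infty$ for some fixed $k$. Fix $\lambda>1$, put $p=\lambda/\Delta_n$, and let $y>0$ solve $y=1-e^{-\lambda y}$.

- If the $G_n$ are infinite, then $\mathbb P_p(x\leftrightarrow\infty)\to y$ uniformly in $x$.
- If they are finite, the proportions of vertices in the largest and second largest clusters converge in probability to $y$ and $0$.

The hypothesis holds if, for some $\alpha>0$ and $M_n\to\infty$, all finite sets with $\Delta_n/4\le|A|\le|V|/2$ satisfy $|\partial A|\ge M_n\Delta_n(|A|/\Delta_n)^\alpha$. Linear expansion is the case $\alpha=1$.

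We have not optimised exponents. On spread-out $\mathbb Z^d$, the rates in [6, 9, 10] are sharper.

### Method

Frei and Perkins [6] view a cluster as an SIR epidemic. They write its growth as a supercritical drift minus an *interference* term, which counts attempts to infect sites already reached. Interference cancels the drift where the epidemic has local density of order $\varepsilon$, and they use this to prove extinction.

We use the same balance in the opposite direction. Since only interference can stop the growth, an epidemic present everywhere at a tiny density must have density of order $\varepsilon$ everywhere. This remains true after conditioning on $\{S\nleftrightarrow T\}$, however unlikely that event is (Section 3).

The initial tiny density comes from choosing $S$ and $T$ extremally with respect to a capacity (Sections 2 and 4). The clusters of $S$ and $T$ must then touch in many places, which makes disconnection expensive. The use of capacity as a potential was suggested by mistake bounds for online learning on graphs [8].

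## 2. Two facts about capacity

In Sections 2–4 we assume the hypotheses of Theorem 3. Taking $C_k\ge3$, we have $m\le\Delta/4$. Put $q=1+1/k\in(1,2]$.

A *pair* $(S,T)$ consists of disjoint sets with $|S|,|T|\ge m$ and $V\setminus T$ finite. Define
$$\mathcal E(f)=\frac1\Delta\sum_{e\in E}|\nabla f(e)|^q,\qquad \operatorname{cap}(S,T)=\min\{\mathcal E(f):f|_S=1,\ f|_T=0\}.$$
This is a finite-dimensional problem. Fix a minimiser with values in $[0,1]$ and call it the *potential* of $(S,T)$.

**Lemma 5.** Every pair has $\operatorname{cap}(S,T)\ge m/324$.

*Proof.* Let $h$ be the potential. One of $(2h-1)_+$ and $(1-2h)_+$ has finite support of size at most $|V|/2$; call it $f$. Then $0\le f\le1$, we have $f=1$ on at least $m$ vertices, and $\mathcal E(f)\le4\mathcal E(h)$.

List the values of $f$ as $f_1\ge f_2\ge\cdots$, padding with zeros. Let $n=\lceil\Delta/4\rceil$, $t_0=1$, and $t_j=f_{jn}$ for $j\ge1$. Put $\delta_j=t_j-t_{j+1}$, and let $f^{(j)}$ be $f$ truncated to $[t_{j+1},t_j]$. Then $\sum_j\delta_j=1$. Since $\sum_j|\nabla f^{(j)}|=|\nabla f|$, we also have $\sum_j\mathcal E(f^{(j)})\le\mathcal E(f)$.

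Fix $j$ with $\delta_j>0$. Call an edge *long* if $|\nabla f^{(j)}|\ge\delta_j/3$, and let $L$ be the number of long edges. Set
$$A=\{f\ge t_j-\delta_j/3\},\qquad M=\{t_{j+1}+\delta_j/3<f<t_j-\delta_j/3\}.$$
Fewer than $\Delta/4$ vertices have values in $(t_{j+1},t_j)$, so $L\ge\frac34\Delta|M|$. Every edge of $\partial A$ is long or meets $M$. Hence $|\partial A|\le L+\Delta|M|\le3L$.

We have $\max(jn,m)\le|A|\le|V|/2$. Therefore $|\partial A|\ge\Delta\Phi_j$, where we set $\Phi_0=m/2$. For $j=0$ this uses $b\ge m$ when $|A|\ge\Delta/4$, and $|\partial A|\ge\frac34\Delta|A|$ otherwise. Thus $\mathcal E(f^{(j)})\ge\Phi_j\delta_j^q/27$.

By Hölder's inequality and $I_k\ge2m$,
$$1=\Big(\sum_{j\ge0}\delta_j\Big)^q\le\Big(\sum_{j\ge0}\Phi_j\delta_j^q\Big)\Big(\sum_{j\ge0}\Phi_j^{-k}\Big)^{1/k}\le27\,\mathcal E(f)\cdot\frac3m.\qquad\square$$

**Lemma 6.** There is $\kappa=\kappa(k)>0$ with the following property. Let $(S,T)$ be a pair with potential $h$, and let $X$ be a set of $m$ vertices outside $S\cup T$.

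- If $h\ge1/2$ on $X$, then $\operatorname{cap}(S,T\cup X)\ge\operatorname{cap}(S,T)+\kappa m$.
- If $h\le1/2$ on $X$, then $\operatorname{cap}(S\cup X,T)\ge\operatorname{cap}(S,T)+\kappa m$.

*Proof.* In the first case, let $f$ be the potential of $(S,T\cup X)$ and put $w=(h-2f)_+$. Then $w=0$ on $S\cup T$ and $w\ge1/2$ on $X$. Testing $\operatorname{cap}(X,T)$ with $\min(2w,1)$ and using Lemma 5 gives $4\mathcal E(w)\ge m/324$. So it suffices to prove
$$\mathcal E(w)\le C(q)\,\big(\mathcal E(f)-\mathcal E(h)\big). \tag{2}$$

Orient each edge so that $\alpha=\nabla h\ge0$. Put $\beta=\nabla f$ and $z=\nabla w$, so that $z$ lies between $0$ and $\alpha-2\beta$. Let
$$R=|\beta|^q-\alpha^q-q\alpha^{q-1}(\beta-\alpha)\ge0.$$
We claim that
$$|z|^q+2\alpha^{q-1}z\le C(q)R. \tag{3}$$
If $|\beta-\alpha|\le\alpha/2$, then $z\in[-2\alpha,0]$ and the left side is nonpositive. Otherwise, strict convexity, homogeneity and compactness give $R\ge c(q)(\alpha+|\beta|)^q$, while the left side is at most $8(\alpha+|\beta|)^q$. This proves (3).

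Since $h$ is a minimiser, $\sum_e\alpha^{q-1}\nabla v=0$ for every $v$ vanishing on $S\cup T$. Apply this to $v=w$ and $v=f-h$. Summing (3) over the edges then gives (2).

In the second case, let $f$ be the potential of $(S\cup X,T)$ and apply the same argument to $1-h$ and $1-f$. $\square$

## 3. The epidemic conditioned on disconnection

Put $\lambda=1+\varepsilon$ and $\rho=\varepsilon/3$. For a pair $(S,T)$ let
$$F=F(S,T)=-\log\mathbb P_p(S\nleftrightarrow T),\qquad\nu=\mathbb P_p(\,\cdot\mid S\nleftrightarrow T).$$
The conditioning event depends on finitely many edges and has positive probability. Write $\langle\cdot\rangle$ for expectation under $\nu$.

Let $K_S$ and $K_T$ be the sets of vertices connected to $S$ and to $T$, and let $K=K_S\cup K_T$. With $Pf(x)=\Delta^{-1}\sum_{y\sim x}f(y)$, define the local densities
$$g_S=P1_{K_S},\qquad g_T=P1_{K_T},\qquad g=g_S+g_T=P1_K.$$

**Lemma 7 (balance).** Under $\nu$ there is a random function $Z_S$ such that, for every $x$,
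$$1_{K_S}(x)\ge\lambda g_S(x)1_{\{x\notin K\}}+Z_S(x),\qquad\langle Z_S(x)\mid K_T\rangle=0,\qquad\langle(PZ_S(x))^2\rangle\le1/\Delta.$$
The same holds with $S$ and $T$ exchanged.

*Proof.* Given $K_T$, the edges of $G-K_T$ are independent and open with probability $p$. Run an epidemic in this graph, starting with $S$ infected. Test, one at a time, untested edges from an infected vertex to an uninfected one, and infect the latter if the edge is open. There are boundedly many tests, and the final infected set is $K_S$.

Let $Q_x$ be the number of tests aimed at $x$, and put
$$Z_S(x)=1_{K_S\setminus S}(x)-pQ_x.$$
If $x\notin K$, then $Q_x=\Delta g_S(x)$ and the first assertion holds with equality. If $x\in K$, it is trivial.

Now $Z_S(x)$ is the sum of the martingale differences $1_{\{e\text{ open}\}}-p$ over the tests aimed at $x$. So it has conditional mean zero, and in particular $p\langle Q_x\rangle\le1$. By orthogonality of martingale differences,
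$$\Big\langle\Big(\sum_{y\sim x}Z_S(y)\Big)^2\Big\rangle=p(1-p)\sum_{y\sim x}\langle Q_y\rangle\le\Delta.$$
The argument for $T$ is identical, since only finitely many vertices are initially uninfected. $\square$

Add the two inequalities and apply $P$. With $N=|PZ_S|+|PZ_T|$ we get
$$g\ \ge\ \lambda Pg-\lambda P(g1_K)-N,\qquad\langle N(x)\rangle\le2\Delta^{-1/2}. \tag{4}$$
This is a pathwise form of the Frei–Perkins balance. The term $\lambda P(g1_K)$ is the interference.

**Lemma 8 (saturation).** Suppose that $0<t\le\rho$ and that $\nu(g(x)\le t)\le\zeta_0$ for every $x$. Then, for every $x$,
$$\nu\big(g(x)<\rho/2\big)\le\zeta:=4\zeta_0+\frac{12}{\rho t\sqrt\Delta}.$$

*Proof.* Put $u=\min(g,\rho)$ and $d=\rho-u$. We have
$$P(g1_{K^c})\ge P(u1_{K^c})\ge Pu-\rho g,$$
so (4) gives $(1+\lambda\rho)g\ge\lambda Pu-N$. Since
$$(1+\rho)(1+\lambda\rho)\le(1+\varepsilon/3)(1+\varepsilon/2)\le\lambda,$$
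it follows that $g\ge(1+\rho)Pu-N$. Therefore
$$u\ge Pu+\min(Pd,\ \rho\,Pu)-N.$$
The minimum is at least $(Pu)(Pd)$, because $Pu\le1$ and $Pd\le\rho$. Hence
$$d\le Pd-(Pu)(Pd)+N. \tag{5}$$

The function $d$ vanishes at any vertex whose neighbours all lie in $T$. So $\langle d\rangle$ has finite support and attains its maximum at some vertex $o$. There $\langle Pd(o)\rangle\le\langle d(o)\rangle$, and (5) yields
$$\langle Pu(o)\,Pd(o)\rangle\le\langle N(o)\rangle.$$

If $Pu(o)<t/2$, then more than half of the neighbours of $o$ have $g\le t$. By Markov's inequality this has probability at most $2\zeta_0$. Thus $\langle Pd(o)\rangle\le2\langle N(o)\rangle/t+2\rho\zeta_0$. Using (5) again,
$$\max_x\langle d(x)\rangle\le\langle Pd(o)\rangle+\langle N(o)\rangle\le\frac6{t\sqrt\Delta}+2\rho\zeta_0.$$
Markov's inequality applied to $\{d(x)>\rho/2\}$ completes the proof. $\square$

Let $\pi_e$ be the $\nu$-probability that the edge $e$ has one endpoint in $K_S$ and the other in $K_T$. Put
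$$\pi(x)=\frac1\Delta\sum_{e\ni x}\pi_e=\big\langle g_S(x)1_{K_T}(x)+g_T(x)1_{K_S}(x)\big\rangle,\qquad\bar\pi_{xy}=\pi_{xy}+\pi(x)+\pi(y).$$

**Lemma 9 (contacts).** We have
$$\sum_x\pi(x)^2\le4F,\qquad\frac1\Delta\sum_e\bar\pi_e^2\le18F. \tag{6}$$
Moreover, for every $x$ and every $y\sim x$,
$$\langle g_S(x)g_T(x)\rangle\le3\pi(x),\qquad\langle g_S(x)g_T(y)\rangle\le4\bar\pi_{xy}. \tag{7}$$

*Proof.* Consider the event that $S\nleftrightarrow T$ holds even when $e$ is forced open. It does not depend on the state of $e$, and its $\nu$-probability is $1-\pi_e$. Hence $\nu(e\text{ open})=p(1-\pi_e)$.

The relative entropy of $\nu$ with respect to $\mathbb P_p$ equals $F$. Since $\mathbb P_p$ is a product measure, this is at least the sum of the relative entropies of the one-edge marginals. For $r\le p$, the relative entropy of Bernoulli$(r)$ with respect to Bernoulli$(p)$ is at least $(p-r)^2/(2p)$. So
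$$F\ge\frac p2\sum_e\pi_e^2\ge\frac1{2\Delta}\sum_e\pi_e^2.$$
Both bounds in (6) follow by Cauchy–Schwarz.

Next, let $\Xi\in[0,1]$ be a function of $K_T$. Lemma 7 gives $\langle\Xi\,g_S(x)1_{\{x\notin K\}}\rangle\le\langle\Xi\,1_{K_S}(x)\rangle$. Adding the contributions of $\{x\in K_S\}$ and $\{x\in K_T\}$,
$$\langle\Xi\,g_S(x)\rangle\le2\langle\Xi\,1_{K_S}(x)\rangle+\pi(x). \tag{8}$$
Taking $\Xi=g_T(x)$ gives the first bound in (7). For the second, take $\Xi=g_T(y)$, and then use (8) with $S$ and $T$ exchanged to get $\langle1_{K_S}(x)g_T(y)\rangle\le2\pi_{xy}+\pi(y)$. $\square$

## 4. Proof of Theorem 3

Let $\gamma=\gamma(k)\le1/16$ be a small constant, fixed in Step 4. Put
$$\delta=\gamma\rho^{3k},\qquad t=\delta\rho,\qquad\sigma=16t/\kappa.$$
The theorem is trivial for intersecting sets, so let $(S_0,T_0)$ be a pair. Among the finitely many pairs with $S\supset S_0$ and $T\supset T_0$, choose one minimising
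$$F(S,T)-\sigma\operatorname{cap}(S,T).$$
We will show that this minimum is nonnegative. Lemma 5 then gives $F(S_0,T_0)\ge\sigma m/324$, which is the required bound.

From now on $(S,T)$ is the minimising pair, $h$ is its potential, and we use the notation of Section 3.

**Step 1: a small density everywhere.** We claim that every $x$ satisfies
$$\min\big\{\nu(g_S(x)\le t),\ \nu(g_T(x)\le t)\big\}\le\zeta_0:=e^{-8tm}. \tag{9}$$

Suppose first that $Y=\{y\sim x:h(y)\ge1/2\}$ has at least $\Delta/2$ elements. Note that $Y\cap T=\emptyset$. If $X\subset Y\setminus S$ has $m$ elements, then minimality and Lemma 6 give
$$\nu(X\cap K_S=\emptyset)=e^{F(S,T)-F(S,T\cup X)}\le e^{-\sigma\kappa m}=e^{-16tm}.$$
If $X$ meets $S$, the probability on the left is zero.

Now choose $X$ uniformly among the $m$-subsets of $Y$, independently of the configuration. On the event $\{g_S(x)\le t\}$, it misses $K_S$ with probability at least $(1-4t)^m\ge e^{-8tm}$, because $|Y|-m\ge\Delta/4$. Hence $\nu(g_S(x)\le t)\le e^{-8tm}$.

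If $|Y|<\Delta/2$, then at least half of the neighbours of $x$ have $h\le1/2$, and the same argument applies to $g_T$. This proves (9).

**Step 2: density of order $\varepsilon$ everywhere.** By (9), Lemma 8 applies. We have $t=\gamma(\varepsilon/3)^{3k+1}$. If $C_k$ is large enough in terms of $k$ and $\gamma$, the hypotheses on $\Delta$ and $m$ give
$$\sqrt\Delta\ge48t^{-2},\qquad4e^{-8tm}\le\delta/4.$$
Thus $\zeta_0\le\zeta\le\delta/2\le1/32$, and every $x$ satisfies
$$\nu\big(g_S(x)<\rho/4\ \text{ and }\ g_T(x)<\rho/4\big)\le\zeta. \tag{10}$$

**Step 3: a test function.** Let $f(x)=\nu(g_S(x)\ge\rho/4)$. We record three properties of $f$, writing $C$ for absolute constants.

*(a) Steep edges.* For an edge $xy$, (10) and (7) give
$$f(x)-f(y)\le\nu\big(g_S(x)\ge\rho/4,\ g_T(y)\ge\rho/4\big)+\zeta\le64\rho^{-2}\bar\pi_{xy}+\delta/2.$$
So $|\nabla f(e)|\ge\delta$ implies $|\nabla f(e)|\le128\rho^{-2}\bar\pi_e$. By (6),
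$$\frac1\Delta\sum_{e:\,|\nabla f(e)|\ge\delta}|\nabla f(e)|^q\le\frac{\delta^{q-2}}\Delta\sum_{e:\,|\nabla f(e)|\ge\delta}|\nabla f(e)|^2\le C\delta^{q-2}\rho^{-4}F.$$

*(b) Intermediate values.* Let $U=\{1/4<f<3/4\}$. For $x\in U$, each of the events $\{g_S(x)\ge\rho/4\}$ and $\{g_T(x)\ge\rho/4\}$ has probability at least $1/4-\zeta$, by (10). Together with (9), this gives
$$\nu\big(g_S(x)g_T(x)\ge t\rho/4\big)\ge1/4-\zeta-\zeta_0\ge1/8.$$
By (7), $\pi(x)\ge t\rho/96$. Since $t\rho=\delta\rho^2$, (6) yields $|U|\le C\delta^{-2}\rho^{-4}F$.

*(c) Wrong boundary values.* Let
$$D=\{x\in T:f(x)>1/4\}\cup\{x\in S:f(x)<3/4\}.$$
We have $\pi(x)=\langle g_S(x)\rangle$ on $T$ and $\pi(x)=\langle g_T(x)\rangle$ on $S$. Using (10), we find $\pi(x)\ge\rho/32$ on $D$. So $|D|\le C\rho^{-2}F$.

**Step 4: conclusion.** Let $\phi=\min\{1,(2f-1/2)_+\}$. Then $\phi=1$ on $S\setminus D$ and $\phi=0$ on $T\setminus D$. Correcting its values on $D$ increases its energy by at most $|D|$.

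We have $|\nabla\phi|\le2|\nabla f|$. An edge with $|\nabla f|<\delta$ and $\nabla\phi\ne0$ has an endpoint in $U$, so such edges contribute at most $4\delta^q|U|$ to $\mathcal E(\phi)$. By (a), (b) and (c),
$$\operatorname{cap}(S,T)\le\mathcal E(\phi)+|D|\le C_0\,\delta^{q-2}\rho^{-4}F$$
for an absolute constant $C_0$. Since $\sigma=16\delta\rho/\kappa$ and $q-1=1/k$,
$$\sigma\operatorname{cap}(S,T)\le\frac{16C_0}\kappa\,\delta^{1/k}\rho^{-3}F=\frac{16C_0}\kappa\,\gamma^{1/k}F.$$
Choosing $\gamma\le(\kappa/(16C_0))^k$ makes the right side at most $F$. So the minimum is nonnegative.

If $G$ is infinite, fix a set $S_0$ of $m$ vertices and let $V\setminus T_0$ increase to $V$. This gives $\mathbb P_p(S_0\leftrightarrow\infty)>0$, so $p_c\le p$. $\square$

## 5. Transitive graphs

We use the Harris and BK inequalities, and the following known results on infinite transitive graphs.

- **(E1)** (Tessera and Tointon [16].) There is a universal $c_0>0$ such that, if $|B_r|\le c_0r^2|B_1|$ for some $r\ge1$, then the graph has linear growth.
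- **(E2)** (The Coulhon–Saloff-Coste inequality for transitive graphs [12, Lemma 10.46].) If $A$ is finite and $|B_r|\ge2|A|$, then $|\partial A|\ge|A|/(2r)$.
- **(E3)** (Duminil-Copin and Tassion [4].) For a finite set $A\ni x$, let
$$\varphi_p(x,A)=p\sum_{yz\in\partial A,\ y\in A}\mathbb P_p(x\leftrightarrow y\text{ in }A).$$
If $\varphi_p(x,A)<1$, then $p\le p_c$.
- **(E4)** (Hartarsky, Severo and Teixeira [7, Theorem 1.7].) Under superlinear growth, $\Delta p_c$ is bounded by a universal constant.

We use (E4) only to cover bounded $b$ in the upper bound of Theorem 1. The characterisation of (1) does not depend on it. All constants in this section are universal.

### Proof of Theorem 1

**Upper bound.** By (E1), $|B_r|\ge c_0\Delta r^2$ for all $r\ge1$. For finite $A$ with $|A|\ge\Delta/4$, we may therefore apply (E2) with some $r\le C\sqrt{|A|/\Delta}$. This gives $|\partial A|\ge c\sqrt{\Delta|A|}$. Hence
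$$\Phi_j\ge\max(b,c\sqrt j).$$
In particular $b\ge c$. Splitting the sum at $j=b^2$ gives $\sum_j\Phi_j^{-3}\le C/b$, so $I_3\ge cb^{1/3}$.

Take $\varepsilon=C'b^{-1/40}$ with $C'$ large. If $\varepsilon>1/2$, then $b$ is bounded by a universal constant and (E4) suffices. Otherwise, apply Theorem 3 with $k=3$ and $m=\lfloor I_3/2\rfloor$. Its hypotheses are $\Delta\ge C_3\varepsilon^{-40}$ and $m\ge C_3\varepsilon^{-11}$. They hold for large $C'$ because $\Delta\ge b$ and $11/40<1/3$.

**Lower bound.** As in [6], we combine a branching envelope with a finite-size criterion. Let $\varepsilon=\eta b^{-1/2}$, where $\eta$ is a small constant. Since $b\ge c$, we may assume $\varepsilon\le1$. Put $p=(1+\varepsilon)/\Delta$ and $n=\lceil1/\varepsilon\rceil$.

Define $s_0=1$ and $s_{i+1}=1-(1-ps_i)^\Delta$. In any subgraph of $G$, the probability that an open self-avoiding path of length $i$ starts at a given vertex is at most $s_i$. This follows by induction, decomposing according to the first edge and using the Harris inequality.

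The sequence $s_i$ is nonincreasing and satisfies $s_{i+1}\le(1+\varepsilon)s_i-c's_i^2$ for a universal $c'>0$. As long as $s_i\ge2\varepsilon/c'$, this implies $1/s_{i+1}\ge1/s_i+c'/2$. Hence $s_n\le C\varepsilon$.

Let $A$ attain the infimum defining $b$, and let $y\in A$. An open self-avoiding path of length at least $2n$ contains edge-disjoint paths of length $n$ starting from its two ends. Counting the shorter paths and applying the BK inequality to the longer ones,
$$\sum_{x\in A}\mathbb P_p(x\leftrightarrow y\text{ in }A)\le\sum_{i<2n}(1+\varepsilon)^i+|A|s_n^2\le C/\varepsilon+C\varepsilon^2|A|.$$
Since $p|\partial A|\le2b$ and $|A|\ge\Delta/4$,
$$\frac1{|A|}\sum_{x\in A}\varphi_p(x,A)\le Cb\Big(\frac1{\varepsilon\Delta}+\varepsilon^2\Big)=\frac{Cb^{3/2}}{\eta\Delta}+C\eta^2.$$
Choose $\eta$ small, and then require $b\le c\Delta^{2/3}$ with $c$ small. The right side is then less than $1$, and (E3) gives $p_c\ge p$.

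**The characterisation.** If $b\to\infty$, then (1) follows from the upper bound and $p_c\ge1/(\Delta-1)$. Conversely, (1) forces $\Delta\to\infty$, again because $p_c\ge1/(\Delta-1)$. The lower bound then excludes any subsequence on which $b$ is bounded. $\square$

### Blocks

The next lemma adapts the classical method of atoms; see Mader [13].

**Lemma 10.** Let $G$ be infinite and transitive, with $b<\Delta/8$. Then $V$ has an $\operatorname{Aut}(G)$-invariant partition into blocks of size in $(\Delta/2,\,b\Delta]$. Every vertex has the same number $d$ of neighbours outside its block, and $1\le d\le2b$.

*Proof.* Call a finite set $A$ *tight* if $|A|\ge\Delta/4$ and $|\partial A|=b\Delta$. A tight set has more than $\Delta/2$ vertices, since otherwise $|\partial A|\ge|A|\Delta/2\ge\Delta^2/8$.

Let $A$ be a smallest tight set. Suppose that it meets an image $A'\ne A$ of itself under an automorphism. If $|A\cap A'|\ge\Delta/4$, the inequality
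$$|\partial(A\cap A')|+|\partial(A\cup A')|\le|\partial A|+|\partial A'|$$
shows that $A\cap A'$ is tight. Otherwise $|A\setminus A'|=|A'\setminus A|>\Delta/4$, and
$$|\partial(A\setminus A')|+|\partial(A'\setminus A)|\le|\partial A|+|\partial A'|$$
shows that $A\setminus A'$ is tight. Both conclusions contradict minimality.

So the images of $A$ partition $V$. Transitivity makes $d$ constant, and connectedness gives $d\ge1$. The remaining bounds follow from $d|A|=b\Delta$. $\square$

### Proof of Corollary 2

By Theorem 1, it suffices to show that $b\ge\sqrt\Delta/8$. We may assume $b<\Delta/8$ and use the blocks of Lemma 10.

In case 1, some edge $xy$ of $H$ joins two different blocks. Each vertex of the ball $B^H_{r-1}(x)$ is equal or $G$-adjacent to both $x$ and $y$, and lies outside the block of at least one of them. Hence $|B^H_{r-1}|\le2d\le4b$. Since $r\le2(r-1)$,
$$\Delta<|B^H_r|\le|B^H_{r-1}|^2\le16b^2.$$

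In case 2, there would be edges both within and between blocks, because $1\le d<\Delta$. This contradicts edge-transitivity.

In case 3, the block containing the identity would be a nontrivial finite subgroup. This is impossible in a torsion-free group. $\square$

## 6. Proof of Corollary 4

Note that $\Delta_n\to\infty$. Let $y_m(\mu)$ be the probability that a Poisson$(\mu)$ branching process has at least $m$ individuals. As $m\to\infty$, it decreases to the survival probability $y(\mu)$. The latter is continuous in $\mu$, and $y(\lambda)=y$.

Fix $m$ and percolate with parameter $\mu/\Delta_n$. Explore the clusters of two distinct vertices $x,x'$ edge by edge, stopping each exploration once it has found $m$ vertices. Every processed vertex has $\Delta_n-O(m)$ fresh edges, and the explorations meet with probability $O_m(1/\Delta_n)$. So the two events that they reach size $m$ are asymptotically independent, each with limiting probability $y_m(\mu)$, uniformly in $x,x'$.

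Run these explorations with $\mu\in(1,\lambda)$, under the standard monotone coupling with $p=\lambda/\Delta_n$. Suppose that they find disjoint sets $X,X'$ of size $m$, and condition on the explorations. The edges are still independent at parameter $p$. Those not meeting $X\cup X'$ are open with probability $p$. With $r=(1-\mu/\lambda)/2$ and $n$ large, every other edge is closed with probability at most $1-2rp\le(1-p)^r$.

Under any product measure, given the edges not meeting $X$, the probability of $\{X\nleftrightarrow X'\}$ is a product of closing probabilities of edges meeting $X$. By Jensen's inequality, raising these closing probabilities to the power $r$ increases the disconnection probability to at most its $r$-th power. Apply this at $X$ and then at $X'$. Theorem 3 and monotonicity bound the conditional probability of disconnection by
$$\mathbb P_p(X\nleftrightarrow X')^{r^2}\le e^{-c(k,\lambda)r^2m},$$
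for all large $m$ and then all large $n$. Letting $n\to\infty$, $m\to\infty$ and $\mu\uparrow\lambda$, in that order,
$$\liminf_n\ \inf_{x,x'}\mathbb P_p(x\leftrightarrow x')\ge y^2. \tag{11}$$

For infinite graphs, use a single exploration and replace $X'$ by the complement of a large finite set. The same argument gives $\liminf_n\inf_x\mathbb P_p(x\leftrightarrow\infty)\ge y$. The matching upper bound follows from $y_m(\lambda)\downarrow y$.

For finite graphs, let $L_1\ge L_2\ge\cdots$ be the proportions of vertices in the clusters. Let $W_m$ be the proportion of vertices in clusters of size at least $m$. By the exploration estimate and Chebyshev's inequality, $W_m\to y_m(\lambda)$ in probability. We also have
$$L_1+L_2\le W_m+\frac{2m}{|V|},\qquad\sum_iL_i^2\le L_1W_m+\frac m{|V|}.$$
Letting $m$ grow, the first inequality gives $L_1+L_2\le y+o(1)$ in probability. The second, together with (11), gives $\liminf\mathbb E L_1\ge y$. Hence $L_1\to y$ and $L_2\to0$ in probability. $\square$
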